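# Uniformly coupled qubit chains for universal adiabatic quantum computers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ZZXX and ZX Hamiltonians of Biamonte and Love are QMA-complete when any two qubits may be coupled with an adjustable strength. We show that neither freedom is needed. Both models remain QMA-complete on a line with the same coupling on every bond, and the single product $Z_jX_{j+1}$ is already enough. More generally, a uniform qubit chain in arbitrary local fields is QMA-complete for every coupling that is not of Ising type, while the Ising chain lies in StoqMA. For the Heisenberg chain and all other XXZ chains, fields of bounded strength suffice. This answers a question of Gharibian, Karaiskos and Rudolph. Every non-Ising chain also supports universal adiabatic computation in which only the local fields are varied.

---

How much of an adiabatic quantum computer has to be programmable? Such a computer moves slowly from a ground state that is easy to prepare to one that holds the result of a computation [1]. It is as powerful as the circuit model [2], and the Hamiltonians that make it so come from the study of the problem LOCAL HAMILTONIAN. Here one is given a Hamiltonian with polynomially bounded coefficients, and must decide whether its ground energy is at most $a$ or at least $b$, where $b-a$ is at least inverse polynomial.

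Kitaev proved this problem QMA-complete for 5-local terms [3]. Kempe, Kitaev and Regev reached 2-local terms [4], and Oliveira and Terhal placed them on a square lattice [5]. Biamonte and Love [6] showed that $X$ and $Z$ fields suffice together with either $ZZ$ and $XX$ couplings or $ZX$ couplings. Their couplings have adjustable strengths and an unrestricted interaction graph.

Later work removed more of this freedom. Schuch and Verstraete treated the two-dimensional Heisenberg model in local fields [7]. Cubitt and Montanaro classified two-qubit interactions on general graphs [8], and Piddock and Montanaro obtained hardness on two-dimensional lattices without fields [9]. Unit weights are now known to suffice on general graphs; see Hecker [10] and the references there.

On a line, Aharonov, Gottesman, Irani and Kempe proved hardness for particles of fixed dimension [11], which Hallgren, Nagaj and Narayanaswami lowered to eight [12]. Very recently Gharibian, Karaiskos and Rudolph reached qubits [13], using $XX$, $YY$ and $ZZ$ couplings whose strengths vary widely along the chain. They also announce hardness for a coupling pattern of period 13, with nonzero couplings equal to $-1$ and fields of norm below 2. They ask whether the period can be one, and in particular whether the Heisenberg chain in local fields is QMA-complete.

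We answer both questions. Write $\boldsymbol\sigma=(X,Y,Z)$, fix a real $3\times3$ matrix $M$, and consider the open chain

$$H_M=\sum_{j=1}^{n-1}\boldsymbol\sigma_j\cdot M\boldsymbol\sigma_{j+1}+\sum_{j=1}^n\mathbf b_j\cdot\boldsymbol\sigma_j .$$

Only the length and the fields $\mathbf b_j$ depend on the instance. Fixed coupling constants are assumed algebraic. Call $M$ *Ising* if it is a multiple of $\mathbf e\mathbf e^T$ for some unit vector $\mathbf e$. Call $M$ *planar* if its $y$ row and $y$ column vanish.

**Theorem 1.** *For any fixed nonzero $J$ and $K$, LOCAL HAMILTONIAN is QMA-complete for each of the chains*

$$H_{\rm ZZXX}=\sum_j(h_jZ_j+\Delta_jX_j)+J\sum_jZ_jZ_{j+1}+K\sum_jX_jX_{j+1},$$

$$H_{\rm ZX}=\sum_j(h_jZ_j+\Delta_jX_j)+\sum_jZ_jX_{j+1}.$$

**Theorem 2.** *If $M$ is Ising, LOCAL HAMILTONIAN for $H_M$ is in StoqMA. Otherwise it is QMA-complete, and for planar $M$ this holds with $X$ and $Z$ fields only.*

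**Theorem 3.** *For each fixed coupling $\pm(XX+YY)+\lambda ZZ$ there is a constant $B$ such that the problem is QMA-complete with all $|\mathbf b_j|\le B$. One may take $B=5/3$ for the Heisenberg ferromagnet $M=-I$, and $B=6$ for the antiferromagnet $M=I$.*

**Theorem 4.** *Let $M$ be non-Ising. Given a quantum circuit and $\epsilon>0$, one can efficiently compute polynomially bounded fields $\mathbf b_j(s)$, $0\le s\le1$, such that:*

1. *the ground state of $H_M(0)$ is within $\epsilon$ of a known product state;*
2. *$H_M(s)$ has an inverse polynomial gap for all $s$, and its ground state can be followed adiabatically in polynomial time;*
3. *single-qubit measurements on the final ground state sample the output of the circuit to within $\epsilon$.*

*For planar $M$ only $X$ and $Z$ fields are used.*

*Structure.* We start from a real chain with couplings of finite range. The main step is an overpass gadget, which carries a $ZZ$ coupling past any bounded number of working qubits using one product term per bond. Two further gadgets make all bonds identical, and a fourth bounds the fields. We then construct the adiabatic path. The proofs do not use Ref. [13].

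## I. The Problem

We need to reproduce the low-energy behaviour of one chain with a more restricted one. We use the notion of simulation from Refs. [14, 15].

Let $E$ be an isometry, called the encoding. We say that $H'$ *simulates* $H$ to accuracy $\epsilon$ if, for some $g>0$ and real $c$, the following holds. The operator $H'/g-c$ has an invariant subspace that is the range of an isometry $\tilde E$ with

$$\|\tilde E-E\|\le\epsilon,\qquad \|\tilde E^\dagger(H'/g-c)\tilde E-H\|\le\epsilon ,$$

and its eigenvalues outside this subspace are at least $\|H\|+1-\epsilon$.

"Polynomial" will mean polynomial in the number of qubits, the magnitude of the coefficients of $H$, and $1/\epsilon$. We require $H'$, $g$, $1/g$ and $c$ to be polynomially bounded and computable in polynomial time. A simulation then transfers QMA-hardness. A fixed number of simulations can be composed by running each with polynomially smaller $\epsilon$ than the one before [14, 15]. All coefficients below come from explicit formulas or matrices of constant size, and the final fields are rounded to sufficient precision.

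**Lemma 1.** *Let $E$ be an isometry on $\mathbb C^d$, and let $H$ have at most $d$ eigenvalues below $\Gamma>0$. Suppose that a linear map $F$ satisfies $\|F-E\|\le\zeta\le1/10$ and $\|HF\|\le r\le\zeta\Gamma$. Then there is an isometry $\tilde E$ onto the span of the $d$ lowest eigenvectors of $H$ with*

$$\tilde E=E+O(\zeta),\qquad \tilde E^\dagger H\tilde E=E^\dagger HF+O(\zeta r).$$

*Proof.* Let $P$ be the spectral projector of $H$ below $\Gamma$. Then $\|(1-P)F\|\le r/\Gamma\le\zeta$, so $\|PF-E\|\le2\zeta$ and $P$ has rank $d$. Put $R=(F^\dagger PF)^{-1/2}=1+O(\zeta)$ and $\tilde E=PFR$. Then $\tilde E^\dagger H\tilde E=\tilde E^\dagger HFR$, and both estimates follow. ∎

This gives the standard second-order gadget estimate [4, 14].

**Lemma 2.** *Let $H_0\ge0$ have the range of $E$ as its kernel and a gap of at least $1/2$. Let $G$ be its pseudoinverse. Suppose $E^\dagger VE=0$ and $1,\|V\|,\|W\|\le\Lambda$. For sufficiently large $\Omega=\mathrm{poly}(\Lambda,1/\epsilon)$,*

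$$H'=\Omega H_0+\sqrt\Omega\,V+W\quad\text{simulates}\quad H_{\rm eff}=E^\dagger(W-VGV)E .$$

*Proof.* Take $F=E-\Omega^{-1/2}GVE$. Since $H_0GVE=VE$,

$$H'F=(W-VGV)E-\Omega^{-1/2}WGVE .$$

Lemma 1 applies with $\Gamma=\Omega/4$, $\zeta=2\Lambda/\sqrt\Omega$ and $r=O(\Lambda^2)$. The error is $O(\Lambda^3/\sqrt\Omega)$. ∎

We apply this lemma to the whole chain at once, so it covers all interference between gadgets. We write $\hat n=|1\rangle\langle1|=(1-Z)/2$ and usually drop multiples of the identity.

### A. The QMA-completeness of real chains of finite range

Our starting point is the QMA construction of Ref. [11], with the correction noted in Ref. [12]. It turns a circuit into a nearest-neighbour Hamiltonian on a line of particles of fixed dimension. The Hamiltonian is real when the gates are real, and real gates are sufficient [6, 16]. We use two properties of it.

* **(F1)** Applied to verification circuits, it gives a QMA-hard ground energy problem.
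* **(F2)** If all inputs are fixed to $|0\rangle$ and the output term is omitted, it is a sum of positive semidefinite terms with an inverse polynomial gap. Its only zero-energy state is the history state, proportional to $\sum_{t=0}^T|\psi_t\rangle$. The state $|\psi_0\rangle$ is a basis state, and a projector $\Pi$ on the first particle fixes it and annihilates every other $|\psi_t\rangle$.

Property (F2) is needed only for Theorem 4.

Store each particle in a fixed number of qubits and penalize the unused levels. This gives a real qubit Hamiltonian of bounded range. We bring it to the form

$$H=\sum_j(h_jZ_j+\Delta_jX_j)+\sum_j(J_jZ_j+K_jX_j)Z_{j+1}+\sum_{(i,k)}J_{ik}Z_iZ_k .\tag{1}$$

The pairs $i<k$ in the last sum are called *links*, and their lengths $k-i$ are bounded by a constant. A *layer* is a set of links whose intervals $\{i,\dots,k\}$ are pairwise disjoint. Links of length at most $R$ form at most $R(R+1)$ layers: sort them by length and by $i$ modulo $R+1$.

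**Lemma 3.** *Every real qubit Hamiltonian of bounded range on a line is simulated by a Hamiltonian (1) on $O(n)$ qubits. The Pauli coefficients of the target enter only the fields, and they enter affinely.*

*Proof.* The first three steps are variants of the mediator gadgets of Refs. [4, 5]. Each mediator $m$ is placed beside the term it serves, so the range stays bounded. In each step $H_0$ conserves every $\hat n_m$, so different mediators produce no cross terms. Terms that a step does not treat are put in $W$.

*Step 1.* Give each real Pauli string $P$ within the range a mediator with $H_0=\hat n_m$ and $V=(P-c/2)X_m$, where $c$ is the coefficient of $P$. This produces $-(P-c/2)^2=cP+\text{const}$. The coefficient $c$ is now a field.

*Step 2.* For commuting Pauli strings $A,B,C$ and $\kappa\in\{0,\frac12\}$, the choice $H_0=\hat n_m(1+\kappa C)$, $V=(A+aB)X_m$ produces

$$-(1+a^2+2aAB)\,\frac{1-\kappa C}{1-\kappa^2}.\tag{2}$$

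A real string has an even number of factors $Y$. It therefore equals $\pm AB$, where $A$ is a product of $X$'s, $B$ is a product of $Z$'s, and the two commute. So (2) with $\kappa=0$ removes every $Y$. Splitting the remaining strings in halves in the same way brings their weight down to at most three in a bounded number of rounds.

*Step 3.* Produce each string $ABC$ of weight three from (2) with $\kappa=\frac12$, and cancel the terms $AB$ and $C$ with $W$. All terms are now products of at most two factors $X$ or $Z$.

*Step 4.* Insert a qubit $j'$ immediately to the right of each qubit $j$. Take $V=0$ and

$$H_0=\tfrac12\sum_j(1-\cos\varphi\,X_{j'}-\sin\varphi\,X_jZ_{j'}).$$

In the kernel, $X_j=\pm1$ is accompanied by the Bloch vector $(\cos\varphi,0,\pm\sin\varphi)$ on $j'$. Hence

$$E^\dagger X_jE=X_j,\qquad E^\dagger Z_jE=\cos\varphi\,Z_j,\qquad E^\dagger Z_{j'}E=\sin\varphi\,X_j .$$

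Obtain $W$ from the target by replacing $Z_j$ with $Z_j/\cos\varphi$ everywhere, and $X_j$ with $Z_{j'}/\sin\varphi$ in two-qubit terms. The result has the form (1). We take $\varphi=\epsilon/n$, so that up to $O(\epsilon)$ the encoding just appends qubits in the state $|+\rangle$. ∎

### B. The overpass gadget

A link has to pass qubits that are themselves in use. We store each qubit in a pair of aligned spins, and let virtual defects travel through the pairs under the link. The dynamics of these defects does not depend on the stored values, for the same reason that the one-dimensional compass model reduces to a transverse Ising chain [17]. We couple the stored values to the defects only at the two ends of the link.

**Lemma 4.** *A Hamiltonian (1) with $w\ge1$ layers is simulated by one with $w-1$ layers, on twice as many qubits and with links twice as long.*

*Proof.* Choose a layer to remove. Call the bond $j$, which joins $j$ and $j+1$, *active* if it lies inside an interval of this layer. Let $\eta_j=\eta$ on active bonds and $\eta_j=0$ elsewhere, where $0<\eta\le1/(4n)$. Replace qubit $j$ by two consecutive qubits $a_j,b_j$, and put

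$$H_0=\tfrac12\sum_j(1-Z_{a_j}Z_{b_j})+\sum_j\eta_jX_{b_j}X_{a_{j+1}}-e_0 .$$

*The ground space.* For $z\in\{\pm1\}^n$, let $|z,\emptyset\rangle$ be the basis state with $Z_{a_j}=Z_{b_j}=z_j$. For a set $S$ of active bonds, put

$$|z,S\rangle=\prod_{j\in S}X_{b_j}X_{a_{j+1}}|z,\emptyset\rangle .$$

These basis states are distinct, because the misaligned pairs determine $S$. Set $\mu_j=-1$ for $j\in S$ and $\mu_j=1$ otherwise. In the state $|z,S\rangle$,

$$Z_{a_j}=z_j\mu_{j-1},\qquad Z_{b_j}=z_j\mu_j .\tag{3}$$

For fixed $z$, the operator $H_0+e_0$ preserves the span of these states and acts on it by a matrix that is independent of $z$. This matrix is a sum of independent chains, one for each link of the layer. For a link of length $\ell$, with its bonds renumbered $1,\dots,\ell$, the chain is

$$T=\tfrac12\sum_{p=0}^{\ell}(1-\mu_p\mu_{p+1})+\eta\sum_{p=1}^{\ell}\mu^x_p,\qquad \mu_0=\mu_{\ell+1}=1,$$

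where $\mu^x_p$ flips $\mu_p$.

Let $\xi$ be the product of the ground states of these chains, and $e_0\le0$ their total energy. Define $E|z\rangle=\sum_S\xi(S)|z,S\rangle$. The $\eta$ terms have norm at most $1/4$, so only $2^n$ eigenvalues of $H_0+e_0$ lie below $3/4$. The range of $E$ is therefore the whole kernel of $H_0$, and the gap is at least $3/4$. Both $E$ and $G$ differ from their values at $\eta=0$ by $O(n\eta)$.

*The response of one chain.* In the ground state of $T$, reflection symmetry gives $\langle\mu_1\rangle=\langle\mu_\ell\rangle=:\bar\mu$. Let $G_T$ be the pseudoinverse of $T$ minus its ground energy, and define

$$\chi=\langle(\mu_1-\bar\mu)\,G_T\,(\mu_\ell-\bar\mu)\rangle .$$

We claim that $\chi\ge c_\ell\,\eta^{2\ell}$ for a constant $c_\ell>0$.

In the variables $\tau_p=\mu_p\mu_{p+1}$, the chain $T$ is, up to a constant, the sector $\prod_p\tau_p=1$ of

$$-\sum_{p=0}^{\ell}w_{2p+1}\tau_p+\sum_{p=1}^{\ell}w_{2p}\tau^x_{p-1}\tau^x_p,\qquad w_{\rm odd}=\tfrac12,\quad w_{\rm even}=\eta .$$

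This sector contains the ground state, since $\ell\eta\le1/4$. Let $N=2\ell+2$, and let $A$ be the symmetric tridiagonal $N\times N$ matrix with zero diagonal and off-diagonal entries $w_1,\dots,w_{N-1}$. By the free-fermion solution [18], the ground energy $e$ is minus the sum of the positive eigenvalues of $A$. Equivalently,

$$e=-\frac1\pi\int_0^\infty\ln\frac{D(\omega)}{\omega^N}\,d\omega,\qquad D(\omega)=\det(\omega+iA).$$

Since $\tau_0=\mu_1$ and $\tau_\ell=\mu_\ell$, second-order perturbation theory gives $\partial^2e/\partial w_1\partial w_{N-1}=-2\chi$.

Put $x=w_1^2$ and $y=w_{N-1}^2$. Let $D_{p,q}$ be the principal minor of $\omega+iA$ on rows $p,\dots,q$, with an empty minor equal to 1. Expanding at both ends,

$$D=\omega^2D_{2,N-1}+\omega xD_{3,N-1}+\omega yD_{2,N-2}+xyD_{3,N-2}.$$

The Desnanot–Jacobi identity then gives

$$D^2\,\partial_x\partial_y\ln D=\omega^2\,(D_{2,N-1}D_{3,N-2}-D_{3,N-1}D_{2,N-2})=\omega^2\prod_{p=2}^{N-2}w_p^2 .$$

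Therefore

$$\chi=\frac{\eta^{2\ell}}{2\pi\,4^{\ell-1}}\int_0^\infty\frac{\omega^2}{D(\omega)^2}\,d\omega .$$

As $\|A\|\le1$, we have $0<D\le(1+\omega^2)^{\ell+1}$, and the claim follows.

*The perturbation.* Move each $K_j$ by at most $\epsilon/n$ so that $|K_j|\ge\epsilon/n$, and set $K_n=1$. Omit terms that refer to sites outside the chain. Take $V=V_1+V_2$, where

$$V_1=\sum_j\Big[-\tfrac12K_jX_{a_j}+X_{b_j}\big(\Delta_j/K_j+Z_{a_{j+1}}\big)+\eta_jJ_jZ_{b_j}X_{a_{j+1}}\Big],$$

$$V_2=\sum_{(i,k)\ \text{in the layer}}\Big[(Z_{b_i}-\bar\mu Z_{a_i})-\frac{J_{ik}}{2\chi}(Z_{a_k}-\bar\mu Z_{b_k})\Big].$$

Here $\bar\mu$ and $\chi$ are the values for the length $k-i$. Also take

$$W=\sum_jJ_jZ_{b_j}Z_{a_{j+1}}+\sum_j\Big(h_j+\frac{2\Delta_{j-1}}{K_{j-1}}\Big)Z_{b_j}+\sum_{\text{other links}}J_{ik}Z_{b_i}Z_{b_k}.$$

The product of all $2n$ operators $Z$ equals 1 on the range of $E$. It commutes with $H_0$ and $V_2$, and anticommutes with $V_1$. Hence $E^\dagger V_1E=0$ and $E^\dagger V_1GV_2E=0$ exactly. This matters because $V_2$ grows as $\eta$ decreases.

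The bonds $i-1$ and $k$ next to a link $(i,k)$ are inactive. By (3), the term of $V_2$ for this link acts on the states $|z,S\rangle$ as

$$z_i(\mu_i-\bar\mu)-\frac{J_{ik}}{2\chi}\,z_k(\mu_{k-1}-\bar\mu).$$

It has zero mean in $\xi$ and excites only the chain of that link. Thus, again exactly, $E^\dagger V_2E=0$ and

$$-E^\dagger V_2GV_2E=\sum_{(i,k)\ \text{in the layer}}J_{ik}Z_iZ_k+\text{const}.\tag{4}$$

The norms of $V_1$ and $W$ have polynomial bounds that do not depend on $\eta$. We may therefore evaluate their contributions at $\eta=0$, with an error of $\eta$ times a polynomial. At $\eta=0$ the $j$th term of $V_1$ misaligns pair $j$ alone, at energy 1, and $X_{a_j}X_{b_j}$ acts as the encoded $X_j$. So

$$-E^\dagger V_1GV_1E=\sum_j\Big[\Delta_jX_j+K_jX_jZ_{j+1}-\frac{2\Delta_j}{K_j}Z_{j+1}\Big]+\text{const}.\tag{5}$$

The sum of (4), (5) and $E^\dagger WE$ is the target (1). First choose $\eta$ inverse polynomial and small enough. Then $\|V_2\|$ is polynomial, because $\ell$ is bounded, and Lemma 2 supplies $\Omega$.

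*The form of the simulator.* The four couplings between $b_j$ and $a_{j+1}$ combine into one product,

$$\big(J_jZ_{b_j}+\sqrt\Omega\,X_{b_j}\big)\big(Z_{a_{j+1}}+\eta_j\sqrt\Omega\,X_{a_{j+1}}\big).$$

Rotate $a_{j+1}$ about the $y$ axis so that the second factor becomes a multiple of $Z$. The coupling inside each pair then has the form $(J'Z_a+K'X_a)Z_b$. The remaining links touch only the qubits $b_j$, which are not rotated, and they still form $w-1$ layers. The simulator is thus of the form (1). ∎

A bounded number of applications removes every link and leaves

$$H=\sum_j(h_jZ_j+\Delta_jX_j)+\sum_j(J_jZ_j+K_jX_j)Z_{j+1}.\tag{6}$$

### C. The fixed-angle gadget

In (6), each qubit couples to its left neighbour along one axis and to its right neighbour along another. The angle between these axes still depends on the instance.

Fix a periodic sequence $\theta_p$ with $\sin\theta_p\ne0$. A *skew chain* is a Hamiltonian

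$$\sum_p(h_pZ_p+\Delta_pX_p)+\sum_pt_p\,(\cos\theta_p\,Z_p+\sin\theta_p\,X_p)\,Z_{p+1}\tag{7}$$

with arbitrary real weights $t_p$.

**Lemma 5.** *For any such sequence, skew chains simulate (6).*

*Proof.* Replace qubit $j$ by three consecutive qubits $l_j,q_j,m_j$, omitting $m_n$. The qubit $q$ couples to the left through $Z_q$ and to the right through $N=cZ_q+sX_q$, where $s\ne0$.

On $l$ and $m$, make real changes of basis so that each couples to the right through $Z$. After absorbing factors into the weights, their left operators are

$$L=-|\cos\theta_l|\,Z_l+|\sin\theta_l|\,X_l\qquad\text{and}\qquad X_m+\cot\theta_m\,Z_m .$$

On each pair $(l,q)$ put

$$d=4+Z_q-3X_l-2(1+Z_q)Z_l .$$

For $Z_q=1$ the levels of $d$ are $0$ and $10$, and the ground state $\phi_+$ of $l$ has Bloch vector $(\frac35,0,\frac45)$. For $Z_q=-1$ the levels are $0$ and $6$, and $\phi_-=|+\rangle$. Thus $\gamma:=\langle\phi_+|\phi_-\rangle=2/\sqrt5$, and

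$$\langle L\rangle_+-\langle L\rangle_-=-\tfrac15\big(4|\cos\theta_l|+2|\sin\theta_l|\big)\neq0 .\tag{8}$$

Encode $|z\rangle$ as $|\phi_z\rangle_l|z\rangle_q|0\rangle_m$. With $|\kappa_j|\le\frac12$, take

$$H_0=\sum_jd_j+\sum_j\hat n_{m_j}(1+\kappa_jL_{j+1}),$$

$$V=\sum_j\Big[(k_jN_j+f_j)X_{m_j}+k_j\cot\theta_{m_j}\,N_j(Z_{m_j}-1)\Big].$$

All couplings here are allowed in (7). The second part of $V$ annihilates encoded states, and the hypotheses of Lemma 2 hold.

When only $m_j$ is excited, $H_0$ acts on pair $j$ as $d_j$ and on pair $j+1$ as $d_{j+1}+1+\kappa_jL_{j+1}$. The latter operator conserves $Z_{q_{j+1}}$. Let $\pi_\pm$ be its spectral measures in the two encoded basis states. Mediator $j$ then contributes

$$-\sum_{z=\pm}\int\Phi(x)\,d\pi_z(x)\otimes|z\rangle\langle z|_{j+1},$$

where $\Phi(x)$ is the compression of $(kN+f)(d+x)^{-1}(kN+f)$ to encoded qubit $j$.

The compression of $N$ is $\bar N=cZ+s\gamma X$. The excited part of $N|\phi_z\rangle|z\rangle$ has squared norm $s^2(1-\gamma^2)=s^2/5$ and energy $8-2z$. Hence

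$$\Phi(x)=\frac{(k\bar N+f)^2}{x}+\frac{k^2s^2}{5}\,(x+8-2Z)^{-1}.$$

Since $\bar N^2$ is a scalar, the two-qubit part of the contribution is $-(\alpha kf\,\bar N_j+\beta k^2Z_j)Z_{j+1}$, with

$$\alpha=\int\frac{d(\pi_+-\pi_-)}{x},\qquad \beta=\frac{s^2}{5}\int\frac{d(\pi_+-\pi_-)}{(x+6)(x+10)} .$$

For either integrand $u$, the resolvent expansion gives

$$\int u\,d\pi_\pm=u(1)+\kappa\,u'(1)\langle L\rangle_\pm+O(\kappa^2),\qquad u'(1)\ne0 .$$

By (8), a small constant $|\kappa|$ makes $\alpha$ and $\beta$ nonzero, and the sign of $\kappa$ selects the sign of $\beta$. Only finitely many angles occur, so one value of $|\kappa|$ serves every bond.

We obtain the coupling in (6) by solving

$$\beta k^2=\frac{cK_j}{s\gamma}-J_j,\qquad \alpha kf=-\frac{K_j}{s\gamma}.$$

Move $J_j$ by at most $\epsilon/n$ so that the first right-hand side has modulus at least $\epsilon/n$, and choose the sign of $\kappa_j$ to match it. Then $k$ and $f$ are real and polynomially bounded.

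The remaining effective terms are real one-qubit operators. Since $Z_q$ and $X_q$ compress to $Z$ and $\gamma X$, a sum $W$ of fields on the qubits $q_j$ cancels these terms and supplies the target fields. ∎

### D. The uniform coupling gadget

It remains to produce the weights $t_p$ from identical bonds. We use mediators polarized by strong fields, as Schuch and Verstraete did for the Heisenberg coupling [7]; see also Ref. [8].

**Lemma 6.** *If $M$ is not Ising, the chains $H_M$ simulate all skew chains for some sequence of angles of period at most two. For planar $M$ only $X$ and $Z$ fields are needed.*

*Proof.* Insert a mediator $m_j$ between $j$ and $j+1$. For unit vectors $\mathbf e_j$ and numbers $0<t_j\le1$, take

$$H_0=\sum_j\frac{1-\mathbf e_j\cdot\boldsymbol\sigma_{m_j}}{2t_j},\qquad V=\sum_j(\boldsymbol\sigma_{m_j}-\mathbf e_j)\cdot(M^T\boldsymbol\sigma_j+M\boldsymbol\sigma_{j+1}),$$

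and let $W$ consist of fields. After division by $\sqrt\Omega$, every bond of the simulator has coupling exactly $M$.

Write $Q_{\mathbf e}=I-\mathbf e\mathbf e^T$. In the state polarized along $\mathbf e$,

$$\langle(\sigma^a-e_a)(\sigma^b-e_b)\rangle=(Q_{\mathbf e})_{ab}+i\sum_c\varepsilon_{abc}e_c .$$

The antisymmetric part cancels in terms that involve both neighbours. Up to one-qubit terms, which we correct with $W$, the effective bond is therefore

$$-2t_j\;\boldsymbol\sigma_j\cdot MQ_{\mathbf e_j}M\,\boldsymbol\sigma_{j+1}.\tag{9}$$

We seek $MQ_{\mathbf e_j}M=\mathbf u_j\mathbf v_j^T$ with $\mathbf v_j\times\mathbf u_{j+1}\ne0$. There are three cases.

*Rank one.* Here $M=\mathbf u\mathbf v^T$, and $\mathbf u\times\mathbf v\ne0$ because $M$ is not Ising. Choose $\mathbf e$ in the plane of $\mathbf u$ and $\mathbf v$, parallel to neither. Then $MQ_{\mathbf e}M=(\mathbf v\cdot Q_{\mathbf e}\mathbf u)M$ is a nonzero multiple of $M$.

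*Rank two.* Let $\mathcal C$ be the column space of $M$, with unit normal $\mathbf l$. For a unit vector $\mathbf p\in\mathcal C$, take $\mathbf e=\mathbf l\times\mathbf p$. Since $Q_{\mathbf e}=\mathbf p\mathbf p^T+\mathbf l\mathbf l^T$ and $\mathbf l^TM=0$,

$$MQ_{\mathbf e}M=(M\mathbf p)(M^T\mathbf p)^T .$$

The matrix $M^T$ maps $\mathcal C$ onto a plane, and $M$ is not identically zero on $\mathcal C$. So $M^T\mathbf p\times M\mathbf p'$ is a nonzero bilinear map on $\mathcal C\times\mathcal C$. For a generic pair $\mathbf p,\mathbf p'$ it is nonzero in both orders. Use such a pair on alternate bonds.

*Rank three.* With all $t_j=1$ and any fixed $\mathbf e$, (9) is a uniform coupling of rank two. The previous case applies to it.

Now rotate qubit $j$ so that $\mathbf v_{j-1}$ points along $z$ and $\mathbf u_j$ lies in the $xz$ plane. This gives (7) with weights of arbitrary nonzero magnitude, up to an overall scale. Zero weights are approximated by small ones. Conjugating a qubit by $Y$ reverses the signs of its two bonds, and on an open chain this produces every sign pattern.

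For planar $M$ all the vectors $\mathbf e_j,\mathbf u_j,\mathbf v_j$ lie in the $xz$ plane. The gadget and the rotations are then real, so no $Y$ field occurs. ∎

### E. The bounded field gadget

The fields used so far are polynomially large. For XXZ couplings we can bound them, by storing each qubit in the presence or absence of a magnon bound to a well. Wells a logarithmic distance apart exchange magnons at an inverse polynomial rate, so even weak fields are large by comparison. Detuned barrier spins were used for gate-model computation in Ref. [19], and a related encoding by zero or one particle appears in Ref. [10].

**Lemma 7.** *The chain with coupling $\pm(XX+YY)+\lambda ZZ$, with fields bounded as in Theorem 3, simulates*

$$H_{\rm XY}=-\tfrac12\sum_j(X_jX_{j+1}+Y_jY_{j+1})+\sum_j\mathbf b_j\cdot\boldsymbol\sigma_j .$$

*Proof.* Conjugating alternate qubits by $Z$ lets us take the minus sign. Put $U=2(\lambda+1)$ and $u=\max(0,-U)$. Fix $\rho\in(0,1)$ so small that

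$$v_+=(1-\rho)^2/\rho\quad\text{and}\quad v_-=2(1-\rho)\quad\text{satisfy}\quad\gamma_0:=v_+-v_--2u>0 .$$

Let $L$ be odd and $\delta=\rho^{L/2}$. Use sites $y=0,\dots,(n+1)L$. Set $v_y=-v_-$ at the wells $y=L,2L,\dots,nL$, and $v_y=v_+$ elsewhere. Define

$$H=\sum_y\big(1-\mathrm{SWAP}_{y,y+1}+U\hat n_y\hat n_{y+1}\big)+\sum_yv_y\hat n_y .$$

Then $2H$ has the required coupling. It conserves the number of ones, which we call particles, and it annihilates the vacuum $|\mathbf 0\rangle$.

*Trial states.* Let $w(r)=\rho^{|r|}-\rho^{2L-|r|}$ for $|r|\le L$, and $w(r)=0$ otherwise. With $\sigma^+=|1\rangle\langle0|$ and $\nu^2=(1+\rho^2)/(1-\rho^2)$, define

$$a_j^\dagger=\frac1\nu\sum_yw(y-jL)\,\sigma^+_y,\qquad F|x\rangle=\prod_{j:\,x_j=1}a_j^\dagger\,|\mathbf 0\rangle\quad(x\in\{0,1\}^n).$$

Block $j$ consists of the sites whose nearest well is $jL$. Let $\alpha_j^\dagger$ be the part of $a_j^\dagger$ in block $j$, scaled so that $\alpha_j^\dagger|\mathbf 0\rangle$ has norm one. Replacing each $a_j^\dagger$ by $\alpha_j^\dagger$ in $F$ defines an isometry $E$.

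The difference $\beta_j^\dagger=a_j^\dagger-\alpha_j^\dagger$ has norm $O(\delta)$. Write $s_j=|0\rangle\langle1|$ on target qubit $j$. All creation operators commute, so

$$F=\sum_{S\subseteq\{1,\dots,n\}}\Big(\prod_{j\in S}\beta_j^\dagger\Big)E\Big(\prod_{j\in S}s_j\Big).$$

Hence $\|F-E\|\le(1+O(\delta))^n-1=O(n\delta)$ when $n\delta\le1$.

*The action of $H$.* On one particle, $H$ is the graph Laplacian plus the potential $v_y$. Since $2+v_+=\rho+\rho^{-1}$ and $2-v_-=2\rho$, substitution gives $Ha_j^\dagger|\mathbf 0\rangle=c_j^\dagger|\mathbf 0\rangle$, where

$$c_j^\dagger=-\frac\tau\nu\Big(\sigma^+_{(j-1)L}+\sigma^+_{(j+1)L}-2\rho^L\sigma^+_{jL}\Big),\qquad\tau=\rho^L(\rho^{-1}-\rho).$$

The double commutator $[[H,a_j^\dagger],a_k^\dagger]$ vanishes for $|j-k|\ge2$, since no bond meets both supports. For $k=j+1$ call it $p_j^\dagger$. Each bond contributes to $p_j^\dagger$ an operator on its two sites that adds two particles, that is, a multiple of $\sigma_y^+\sigma_{y+1}^+$. There are $O(L)$ such contributions, each of size $O(\rho^L)=O(\delta^2)$. Higher commutators vanish. Commuting $H$ through to the vacuum therefore gives

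$$HF=\sum_jc_j^\dagger Fs_j+\sum_jp_j^\dagger Fs_js_{j+1}.$$

In particular $\|HF\|=O(nL\delta^2)$.

At a well, $E^\dagger\sigma^+_{jL}E=s_j^\dagger/\nu+O(\delta)$. At the two end sites this compression is zero. The compression of $\sigma_y^+\sigma_{y+1}^+$ is zero inside a block and $O(\delta^2)$ across a block boundary. With $g=\tau/\nu^2=\Theta(\delta^2)$, it follows that

$$E^\dagger HF=-g\sum_j(s_j^\dagger s_{j+1}+s_{j+1}^\dagger s_j)+O(n^2L\delta^3).$$

Add the fields

$$W=g\sum_j\big(\nu b_j^xX_{jL}+\nu b_j^yY_{jL}+\nu^2b_j^zZ_{jL}\big),$$

and put $\Lambda=nL+\sum_j|\mathbf b_j|$. Then

$$\|(H+W)F\|=O(\Lambda\delta^2),\qquad E^\dagger(H+W)F=g\,(H_{\rm XY}+\text{const})+O(n\Lambda\delta^3).$$

*The gap.* Every bond term of $H$ is at least $-\frac u2(\hat n_y+\hat n_{y+1})$. Using this bound on the bonds between blocks gives $H\ge\sum_jH^{(j)}$, where $H^{(j)}$ acts on block $j$. Using it on the remaining bonds gives $H^{(j)}\ge\sum_y(v_y-u)\hat n_y$, summed over the block.

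Thus $H^{(j)}\ge\gamma_0$ on states with two or more particles, and on one-particle states that vanish at the well. So it has at most two levels below $\gamma_0$. One is the vacuum. The other has energy $O(\delta)$, because $\|H^{(j)}\alpha_j^\dagger|\mathbf 0\rangle\|=O(\delta)$. For small $\Lambda\delta$, the operator $H+W$ therefore has at most $2^n$ eigenvalues below $\gamma_0/2$.

Lemma 1, with $\zeta=\Theta(n\delta)$, now shows that $H+W$ simulates $H_{\rm XY}$ to accuracy $O(n\Lambda\delta)$. A logarithmic $L$ makes this at most $\epsilon$, keeps $1/g$ polynomial, and makes $W$ as small as we wish.

The fields of $2(H+W)$ are bounded by a constant. For $\lambda=\pm1$ we have $u=0$ and may take $\rho=3/10$, so that $v_+=49/30$ and $v_-=7/5$. The fields then have norm at most $U+49/30$. This is below $5/3$ for the ferromagnet ($U=0$) and below $6$ for the antiferromagnet ($U=4$). ∎

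### F. The adiabatic path

We now prove Theorem 4. Pad the circuit with identity gates, so that all but a fraction $\epsilon$ of the history lies after the last original gate. Measuring every particle in the standard basis then samples the output to within $\epsilon$.

*The starting path.* Let $H$ and $\Pi$ be as in (F2), and let $\gamma$ be the gap. Write $H=H_1+H_2$, where $H_1$ collects the terms that touch the first particle. Put

$$D_s=1-(1-s)\Pi,\qquad H(s)=D_sH_1D_s+H_2,\qquad s_0\le s\le1 .$$

This Hamiltonian annihilates $|\psi_0\rangle+s\sum_{t\ge1}|\psi_t\rangle$. Also $H(s)\ge D_sHD_s$, because $D_s\le1$ commutes with $H_2\ge0$. Its gap is therefore at least $s^2\gamma$. For a small inverse polynomial $s_0$, the path starts as close as we wish to the basis state $|\psi_0\rangle$.

*Simulating the path.* Lemma 3 moves all dependence on $s$ into fields. The formulas in Lemmas 3–6 have three further properties.

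* Once $\eta$ and $\Omega$ are chosen for the largest fields on the path, the couplings, the encoding and the scale $g$ do not depend on $s$.
* The new fields are affine functions of the old fields.
* Up to the accuracy of the simulation, basis states are encoded as product states, and each $z_j$ is recorded on one qubit. In Lemmas 3–5 it is recorded in the $Z$ basis of the resulting chain, on $j$, $b_j$ and $q_j$ respectively. In Lemma 6 it is recorded along a known axis.

Run each simulation with accuracy much smaller than $\epsilon$ times the current gap. The new path has an inverse polynomial gap, and its ground state is close to the encoded ground state. The final measurement remains a product of single-qubit measurements.

*The initial state.* Lemmas 4 and 5 can entangle a product state that is not a basis state. Before each use of them we therefore extend the path backwards, so that it starts near $|0\cdots0\rangle$.

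Let the current initial Hamiltonian $H$ have ground energy zero, gap $\gamma'$, and ground state $\psi$ close to $\bigotimes_j|\phi_j\rangle$. Put $H_\phi=\sum_j(1-|\phi_j\rangle\langle\phi_j|)$. By our choice of accuracy we may assume $\langle\psi|H_\phi|\psi\rangle\le\frac12$. For $x\ge0$, the lowest eigenvalue of $H+xH_\phi$ is at most $x/2$, and the second is at least $\max(\gamma',x)$. The gap thus stays at least $\gamma'/2$ while $x$ grows to a polynomial value much larger than $\|H\|$.

Next turn the added fields to the $z$ axis in two linear steps, each through an angle of at most $\pi/2$. They lose at most a factor $\sqrt2$ in strength, so they keep the gap open. The ground state ends within $O(\|H\|/x)$ of $|0\cdots0\rangle$. The $\phi_j$ are real, so only $X$ and $Z$ fields are needed. These three segments, reversed, are the required extension.

The final path has a bounded number of pieces. On each piece the fields are polynomials in $s$ of degree at most two, with polynomially bounded coefficients. The adiabatic theorem [20] bounds the running time by a polynomial in the first two derivatives, the inverse gap and $1/\epsilon$. Applying it to each piece, and rescaling $\epsilon$ by a constant, proves Theorem 4. ∎

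*Summary.* All the problems considered are in QMA [3]. For non-Ising $M$, hardness follows from (F1), Lemma 3, a bounded number of applications of Lemma 4, and Lemmas 5 and 6.

For Ising $M$, rotate the Ising axis to $z$. Then rotate each qubit about $z$ until its transverse field is a nonpositive multiple of $X$. The Hamiltonian is now stoquastic, so the problem is in StoqMA [21]. This proves Theorem 2.

The couplings $JZZ+KXX$ and $ZX$ are planar and not Ising, which gives Theorem 1. The coupling of $H_{\rm XY}$ is not Ising, so Theorem 2 and Lemma 7 give Theorem 3.

## II. Conclusion

The Hamiltonians of Biamonte and Love need neither tunable couplers nor a second spatial dimension. Any fixed non-Ising coupling, repeated along a line of qubits, gives a QMA-complete model and a universal adiabatic computer that is programmed through its local fields. Unless QMA equals StoqMA, no other uniform qubit chain is QMA-hard. For the Heisenberg ferromagnet, Theorem 3 lowers the period in the result announced in Ref. [13] from 13 to one, with the same coupling strength and within the same bound on the fields. We do not obtain the additional feature of that result that only $Z$ fields depend on the instance.

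These are results of principle: iterating the overpass gadget produces polynomials of very high degree. We have proved that bounded fields suffice only for the ground energy problem with XXZ couplings. It remains open whether they suffice for every non-Ising coupling, and whether the Ising chain in arbitrary fields is StoqMA-complete.

## References

1. E. Farhi, J. Goldstone, S. Gutmann and M. Sipser, arXiv:quant-ph/0001106.
2. D. Aharonov, W. van Dam, J. Kempe, Z. Landau, S. Lloyd and O. Regev, SIAM J. Comput. **37**, 166 (2007).
3. A. Kitaev, A. Shen and M. Vyalyi, *Classical and Quantum Computation* (AMS, 2002).
4. J. Kempe, A. Kitaev and O. Regev, SIAM J. Comput. **35**, 1070 (2006).
5. R. Oliveira and B. M. Terhal, Quantum Inf. Comput. **8**, 900 (2008).
6. J. D. Biamonte and P. J. Love, Phys. Rev. A **78**, 012352 (2008); arXiv:0704.1287.
7. N. Schuch and F. Verstraete, Nature Phys. **5**, 732 (2009).
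8. T. Cubitt and A. Montanaro, SIAM J. Comput. **45**, 268 (2016).
9. S. Piddock and A. Montanaro, Quantum Inf. Comput. **17**, 636 (2017).
10. E. Hecker, *QMA-completeness of unweighted two-local Hamiltonians with a fixed interaction*, arXiv:2612.45598.
11. D. Aharonov, D. Gottesman, S. Irani and J. Kempe, Commun. Math. Phys. **287**, 41 (2009).
12. S. Hallgren, D. Nagaj and S. Narayanaswami, Quantum Inf. Comput. **13**, 721 (2013).
13. S. Gharibian, G. Karaiskos and D. Rudolph, *The Local Hamiltonian problem on a line of qubits is QMA-complete*, arXiv:2612.40049.
14. S. Bravyi and M. Hastings, Commun. Math. Phys. **349**, 1 (2017).
15. T. Cubitt, A. Montanaro and S. Piddock, Proc. Natl. Acad. Sci. USA **115**, 9497 (2018).
16. E. Bernstein and U. Vazirani, SIAM J. Comput. **26**, 1411 (1997); T. Rudolph and L. Grover, arXiv:quant-ph/0210187.
17. W. Brzezicki, J. Dziarmaga and A. M. Oleś, Phys. Rev. B **75**, 134415 (2007).
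18. E. Lieb, T. Schultz and D. Mattis, Ann. Phys. **16**, 407 (1961); P. Pfeuty, Ann. Phys. **57**, 79 (1970).
19. S. C. Benjamin and S. Bose, Phys. Rev. Lett. **90**, 247901 (2003).
20. S. Jansen, M.-B. Ruskai and R. Seiler, J. Math. Phys. **48**, 102111 (2007).
21. S. Bravyi, A. J. Bessen and B. M. Terhal, arXiv:quant-ph/0611021.
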